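\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\zz}{\mathbf Z}
\newcommand{\qq}{\mathbf Q}
\newcommand{\ff}{\mathbf F}
\newcommand{\gm}{\mathbf G_m}
\newcommand{\qz}{\qq_l/\zz_l}
\newcommand{\U}{\mathcal U}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Bad}{\operatorname{Bad}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\hi}{{\hat\imath}}

\begin{document}

\begin{center}
{\Large\bf On the norm residue homomorphism\\[1mm] with coefficients in a torus}\\[4mm]
{\em Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
Let $F$ be a field of transcendence degree $n$ over $\bar\ff_p$ and let $l\ne p$ be a prime. We show that the norm residue homomorphism of degree $n$ with $\qz$-coefficients stays surjective when the last copy of $\gm$ is replaced by an arbitrary torus over $F$. No transfers are needed. Equivalently, the $n$-th cohomology of any finite extension of $F$ is generated by symbols which have all entries but one in $F$.
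\end{abstract}

\tableofcontents

\section{Introduction}

The theorem of Voevodsky and Rost \cite{V} identifies $K_n^M(L)/l^r$ with $H^n(L,\mu_{l^r}^{\otimes n})$ for every field $L$ of characteristic different from $l$. In particular $H^n(L,\qz(n))$ is generated by the symbols $\{a_1,\dots,a_n\}\otimes\lambda$, where $a_i\in L^*$ and $\lambda\in\qz$. The theorem gives no control over the entries $a_i$. Our purpose is to show that, in the top degree and over $\bar\ff_p$, all of them but one can be confined to a subfield prescribed in advance.

Precisely, let $l\neq p$ and let $t_1,\dots,t_n$ be any transcendence basis of $L$ over $\bar\ff_p$. We prove that $H^n(L,\qz(n))$ is generated by the symbols
$$\{f_1,\dots,f_{n-1},u\}\otimes\lambda,\qquad f_i\in\bar\ff_p[t_1,\dots,t_n]\setminus\{0\},\quad u\in L^*$$
(Theorem \ref{main}). It follows that for every torus $T$ over a field $F$ of transcendence degree $n$ over $\bar\ff_p$ the cup product
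\begin{equation}\label{torusmap}
K_{n-1}^M(F)\otimes T(F)\otimes\qz\longrightarrow H^n(F,T\{l\}(n-1))
\end{equation}
is surjective (Theorem \ref{torus}). Here $T\{l\}$ is the $l$-primary torsion of $T$, and for $T=\gm$ the map is the norm residue homomorphism. The number $n-1$ is the best possible, and the analogous statement with $\zz/l^r$-coefficients is false for $n\ge2$ (Remark \ref{sharp}). The theorem of \cite{V} is used in the proof.

The closest earlier results concern a finite extension $L/F$ of an arbitrary field. The lemma of Bass and Tate \cite{BT} gives $K_n^M(L)=K_{n-1}^M(F)\cdot L^*$ if $[L:F]\le 3$, or if $[L:F]=l$ and all finite extensions of $F$ have $l$-power degree. Becher \cite{Becher} showed that for separable extensions at most $\log_2[L:F]$ entries have to be taken outside $F$; see also \cite[Section 4]{Pos}. Our result replaces this bound by $1$, for the fields and coefficients considered here. Galois symbols for tori were introduced by Somekawa \cite{Som}. His groups are generated by transfers of symbols from all finite extensions, while the source of (\ref{torusmap}) involves only points over $F$.

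Section \ref{s2} contains the part of the argument which depends on counting points over finite fields. Theorem \ref{abel} concerns sums of real numbers taken over the points of a moving complete intersection. It says that such a sum can satisfy a certain functional equation only for a trivial reason. We restrict the equation to the intersections all of whose points are rational over $\ff_q$, and show that its terms become almost orthogonal as $q$ grows. Totally split hyperplane sections are familiar as a source of linear relations from index calculus on curves \cite{Diem}. The way in which we pass from the Lang--Weil estimate to operator norms is modelled on Tao's algebraic regularity lemma \cite{Tao}.

Section \ref{s3} translates the problem into the language of real valued cocycles attached to the closed points of a smooth projective variety. Section \ref{s4} proves the required vanishing theorem for such cocycles, by induction over the strata of a normal crossing divisor. The main theorems are deduced in Section \ref{s5}.

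One would like to know that $K_{n-1}^M(F)\cdot L^*$ generates $K_n^M(L)\otimes\qz$ in every degree $n$ and for every field $F$ containing an algebraically closed field. We have neither proved nor disproved this. It would imply Bogomolov's freeness conjecture \cite{Bog} in its strong form, which says that the maximal abelian extension of such a field has cohomological dimension at most one (see \cite{CGR}, and \cite[Theorem 4.4]{Harb}, \cite[Theorem 8.1]{Ben} for known cases). What our theorem gives in this direction is Corollary \ref{cd}.

Throughout, $k=\bar\ff_p$ and $l\ne p$. Varieties are irreducible and defined over $k$, and points are $k$-points. A property holds for a \emph{general} point if it holds on a dense open subset.

\section{Computations with hyperplane sections}\label{s2}

For a tuple $v=(v_1,\dots,v_d)$ and $S\subset\{1,\dots,d\}$ we write $v_S=(v_i)_{i\in S}$, and $\hi$ denotes the complement of $\{i\}$. A real function on a subset of a product of $d$ sets is called \emph{degenerate} if it has the form $\sum_i b_i(v_\hi)$. This is a system of linear equations on the values of the $b_i$. Hence a function is degenerate as soon as its restrictions to all finite subsets are. The \emph{box} spanned by tuples $v,v'$ consists of the $2^d$ tuples whose $i$-th entry is $v_i$ or $v_i'$. A degenerate function has zero alternating sum over each box contained in its domain.

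Let $X$ be a smooth projective variety. We call a divisor $H$ \emph{sufficiently ample} if $H\sim cA$ with $A$ very ample and $c\ge6$. Every finite subscheme of length at most $7$ then imposes independent conditions on $|H|$. For a finite set of points $Q$, let $|H|_Q$ be the system of members containing $Q$.

Fix sufficiently ample divisors $H_1,\dots,H_d$, where $d\ge1$. Let $W\subset X^d$ be a finite union of distinct smooth closed subvarieties $W_\kappa$ of dimension $d$, such that each projection $\pr_i:W_\kappa\to X$ is a closed embedding. For $v\in\prod|H_i|$ let $W_\kappa(v_S)$ be the scheme-theoretic intersection of $W_\kappa$ with the $\pr_i^{-1}(v_i)$, $i\in S$, and put $W(v)=\bigcup W_\kappa(v)$. Let $\U\subset\prod|H_i|$ be a non-empty open subset such that for all $v\in\U$:
\begin{enumerate}
\item[(U1)] each $W_\kappa(v_S)$ is smooth of dimension $d-|S|$;
\item[(U2)] each $\pr_i$ is injective on the disjoint union of the finite sets $W_\kappa(v)$.
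\end{enumerate}
This section is devoted to the following statement.

\begin{theorem}\label{abel}
Let $\phi(w,v)$ be a real function defined for $v\in\U$ and $w\in W(v)$. Assume that
\begin{enumerate}
\item for each $w$ the function $v\mapsto\phi(w,v)$ is degenerate;
\item the function $v\mapsto\sum_{w\in W(v)}\phi(w,v)$ is degenerate.
\end{enumerate}
Then for each $\kappa$ there is a degenerate function $b_\kappa$ on $\U$ such that $\phi(w,v)=b_\kappa(v)$ for all $v\in\U$ and $w\in W_\kappa(v)$.
\end{theorem}

No regularity of $\phi$ is assumed. We begin with a form of the standard computation of sectional monodromy (cf. \cite{BH}).

\begin{lemma}\label{mono}
Let $H$ be sufficiently ample, let $C_1,\dots,C_r\subset X$ be distinct smooth irreducible closed curves, and let $|Q|\le3$. Let $O\subset|H|_Q$ be the dense open set of members $u$ which are transversal to each $C_a$ and contain no point of $(C_a\cap C_b)\setminus Q$ for $a\ne b$. Then the finite \'etale cover of $O$ which parametrizes orderings of all the sets $(u\cap C_a)\setminus Q$ is irreducible.
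\end{lemma}

\begin{proof}
We have to show that the monodromy group is the product of the symmetric groups of these sets. The triples $(x,x',u)$, where $x,x'$ are distinct points of $(u\cap C_a)\setminus Q$ and $u\in|H|_Q$, form a projective bundle over an irreducible base. So the monodromy is doubly transitive on the $a$-th set. It remains to find an element which is a transposition of the $a$-th set and the identity on the others.

Choose $x\in C_a\setminus Q$ lying on no other curve, and consider the members of $|H|_Q$ tangent to $C_a$ at $x$. It is one further condition to have contact of order three at $x$, to contain a given additional point, or to be tangent to one of the curves at a point of $Q$. It is two conditions to be tangent to one of the curves at a given additional point. Hence a general such member $u_0$ has contact of order exactly two at $x$ and satisfies the conditions defining $O$ everywhere else.

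The schemes $\{(y,u):y\in (u\cap C_b)\setminus Q\}$ are projective bundles over $C_b\setminus Q$, so they are smooth. Over the strict henselization of $|H|_Q$ at $u_0$ they split into sections and a single piece of degree two. This piece is local and regular, hence irreducible, and it is generically \'etale. It gives the required transposition.
\end{proof}

We use the Lang--Weil estimate \cite{LW} in its uniform form. In a fixed constructible family, a member of dimension at most $r$ defined over $\ff_q$ has $O(q^r)$ rational points, and a geometrically irreducible member of dimension $r$ has $(1+o(1))q^r$ of them. Here $q\to\infty$ through the orders of the finite fields containing a field of definition of all the data.

For a morphism $\pi$ with source $Y$, let $E_\pi$ be the operator on real functions on $Y(\ff_q)$ which averages over the fibres of $\pi$. It is an orthogonal projector for the standard scalar product. We write $E\approx E'$ if the operator norm of $E-E'$ tends to zero.

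\begin{lemma}\label{mix}
Let $\pi_0,\pi_1,\pi_2$ be morphisms with source $Y$ such that $\pi_0$ factors through both $\pi_1$ and $\pi_2$. Assume that all non-empty fibres of $\pi_a$ are irreducible of dimension $r_a$. Assume also that for every $y\in Y$ and a general $y'$ in the fibre of $\pi_0$ through $y$, the set
$$R(y,y')=\{(z,z')\in Y^2:\ \pi_1z=\pi_1y,\ \ \pi_2z=\pi_2z',\ \ \pi_1z'=\pi_1y'\}$$
is non-empty and irreducible of dimension $2r_1+r_2-r_0$. Then
$$E_{\pi_2}E_{\pi_1}\approx E_{\pi_0}\approx E_{\pi_1}E_{\pi_2}.$$
\end{lemma}

\begin{proof}
The matrices $M=E_{\pi_1}E_{\pi_2}E_{\pi_1}$ and $E_{\pi_0}$ are symmetric and stochastic. The pairs $(y,y')$ for which $R(y,y')$ has the stated properties form a constructible set. At such a pair the entries of both matrices are $(1+o(1))q^{-r_0}$, and every row contains $(1+o(1))q^{r_0}$ such pairs. These estimates are uniform in $y$. So in each row the other entries of either matrix add up to $o(1)$, and the absolute values of the entries of $M-E_{\pi_0}$ add up to $o(1)$. Since this matrix is symmetric, $M\approx E_{\pi_0}$. Finally $M-E_{\pi_0}=D^tD$ for $D=E_{\pi_2}E_{\pi_1}-E_{\pi_0}$.
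\end{proof}

The sets $W_\kappa(v)$ form finite \'etale covers of $\U$. Let $e=|W(v)|$, and divide the indices $1,\dots,e$ into blocks of sizes $|W_\kappa(v)|$. Let $Y$ be the finite \'etale cover of $\U$ whose points are the $y=(v,w_1,\dots,w_e)$ such that the $w_s$ in the $\kappa$-th block enumerate $W_\kappa(v)$. For $J\subset\{1,\dots,e\}$ with $|J|\le2$ and a \emph{proper} subset $S\subset\{1,\dots,d\}$ put
$$\pi_{J,S}(y)=(w_J,v_S),\qquad E_{J,S}=E_{\pi_{J,S}}.$$
We abbreviate $\{s\}$ and $\{s,t\}$ to $s$ and $st$, and we set $m_i=\dim|H_i|$.

All non-empty fibres of $\pi_{J,S}$ are irreducible of dimension $\sum_{i\notin S}(m_i-|J|)$. Indeed, let $v\in\U$ and $i\notin S$. The curves
\begin{equation}\label{curves}
C_\kappa=\pr_iW_\kappa(v_\hi)
\end{equation}
are smooth by (U1), connected by ampleness, and distinct by (U2). Lemma \ref{mono} with $Q=\pr_iw_J$ shows that the fibres of $\pi_{J,\hi}$ are irreducible. A fibre of $\pi_{J,S}$ is \'etale over $\prod_{h\notin S}|H_h|_{\pr_hw_J}$. Its projection to the product of the factors with $h\ne i$ is therefore open, and the fibres of this projection are fibres of $\pi_{J,\hi}$. This proves the claim.

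\begin{lemma}\label{two}
\begin{enumerate}
\item For $s\ne t$ one has $E_{s,\hi}E_{t,\hi}\approx E_{\emptyset,\hi}$.
\item If $J\subset J'$, $|J|\le1$ and $|J'\setminus J|\le1$, then $E_{J,S}E_{J',\hi}\approx E_{J,S\setminus\{i\}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply Lemma \ref{mix} with $\pi_1=\pi_{s,\hi}$, $\pi_2=\pi_{t,\hi}$ and $\pi_0=\pi_{\emptyset,\hi}$. Then $R(y,y')$ is the fibre product of two fibres of $\pi_1$ over the curve (\ref{curves}) which contains $\pr_iw_t$. The two maps to this curve have irreducible fibres of codimension one, namely fibres of $\pi_{st,\hi}$. So they are non-constant and hence flat. Thus $R(y,y')$ is non-empty and irreducible of dimension $2m_i-3$, as required.

(2) For $i\notin S$ this is an equality. For $i\in S$ apply Lemma \ref{mix} with $\pi_1=\pi_{J',\hi}$, $\pi_2=\pi_{J,S}$ and $\pi_0=\pi_{J,S\setminus\{i\}}$. Fix $y=(v,w)$ and let $y'=(v',w')$ vary in the same fibre of $\pi_0$. Let $C_\kappa$ and $C'_\kappa$ be the curves (\ref{curves}) attached to $y$ and $y'$. Consider the following open condition on $y'$:
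\begin{enumerate}
\item[$(*)$] for $r\notin J$, the point $\pr_iw_r$ lies on no $C'_\kappa$ and the point $\pr_iw'_r$ lies on no $C_\kappa$.
\end{enumerate}
Suppose that it holds. Every curve meets $v_i$ or $v_i'$ in at least six points, so all the curves $C_\kappa$, $C'_\lambda$ are distinct. The set $Q=\pr_iw_{J'}\cup\pr_iw'_{J'}$ has $2|J'|-|J|\le 3$ elements. A point of $R(y,y')$ consists of a member $u\in|H_i|_Q$ such that $(v_\hi,u)$ and $(v'_\hi,u)$ lie in $\U$, together with an ordering of its points outside $Q$ on each of these curves. By Lemma \ref{mono}, $R(y,y')$ is either empty or irreducible of dimension $m_i-2|J'|+|J|$, which is the required number. The systems $|H_i|_Q$ form a projective bundle over the locus $(*)$, so non-emptiness is an open condition on this locus. It is therefore enough to find one $y'$ which satisfies $(*)$ and has $R(y,y')\ne\emptyset$.

Take $v'_S=v_S$, and for $h\notin S$ let $v'_h$ be a general member of $|H_h|_{\pr_hw_J}$. Choose any enumeration $w'$ with $w'_J=w_J$. Then $(y,y')\in R(y,y')$. Since $v'_i=v_i$, both halves of $(*)$ say that $\pr_iw_r\notin\pr_iW(v')$ for $r\notin J$. For such an $r$, let $\tilde w$ be one of the finitely many points of $W$ with $\pr_i\tilde w=\pr_iw_r$, and suppose that $\tilde w\in W(v')$ for general $v'$. Then $J=\{s\}$ and $\pr_h\tilde w=\pr_hw_s$ for all $h\notin S$. Hence $\tilde w\in W(v)$. As $S$ is proper, (U2) gives $w_r=\tilde w=w_s$, a contradiction. So $(*)$ holds.
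\end{proof}

\begin{proof}[Proof of Theorem \ref{abel}]
Consider the pairs $a=(J,S)$ with $|J|\le1$ and $S$ proper. Order them by inclusion, and let $a\wedge b$ be the componentwise intersection. We claim that
\begin{equation}\label{meet}
E_aE_b\approx E_{a\wedge b}.
\end{equation}
By Lemma \ref{two}(2), $E_{J',T}\approx\prod_{i\notin T}E_{J',\hi}$. Applying the same lemma again we obtain (\ref{meet}) for $a=(J,S)$ and $b=(J',T)$ with $J\subset J'$. The case $J'\subset J$ follows by transposition. Finally let $s\ne t$, choose $i\notin T$ and put $S'=S\setminus\{i\}$. Both parts of the lemma give
\begin{multline*}
E_{s,S}E_{t,T}=E_{s,S}E_{st,\hi}E_{t,T}\approx E_{s,S'}E_{t,T}\\
=E_{s,S'}E_{s,\hi}E_{t,\hi}E_{t,T}\approx E_{s,S'}E_{\emptyset,\hi}E_{t,T}\approx E_{\emptyset,S\cap T}.
\end{multline*}

Let $V_a$ be the image of $E_a$. As in the Hoeffding decomposition, let $V_a^\circ$ be the orthogonal complement of $\sum_{b<a}V_b$ in $V_a$, so that $V_a=\sum_{b\le a}V_b^\circ$. If $a\ne b$ then $a\wedge b$ is strictly smaller than $a$ or than $b$. Hence for $x\in V_a^\circ$ and $x'\in V_b^\circ$ formula (\ref{meet}) gives
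$$\langle x,x'\rangle=\langle x,(E_aE_b-E_{a\wedge b})x'\rangle=o(1)\,\|x\|\,\|x'\|.$$
The number of indices does not depend on $q$. So the sum of all the $V_a^\circ$ is direct for large $q$.

Put $\phi_s(y)=\phi(w_s,v)$ and $V_0=\sum_SV_{\emptyset,S}$. By the first assumption $\phi_s$ lies in $V_0\oplus\bigoplus_SV^\circ_{s,S}$. By the second, $\sum_s\phi_s\in V_0$. Therefore each $\phi_s$ lies in $V_0$. This means that the linear equations
$$\phi(w_s,v)=\sum_ib_i(v_\hi),\qquad (v,w)\in Y(\ff_q),$$
can be solved for the $b_i$. Every finite subset of $Y(k)$ lies in $Y(\ff_q)$ for arbitrarily large $q$, so the same equations can be solved on all of $Y(k)$. If $s$ is in the $\kappa$-th block, then $(w_s,v)$ runs through all pairs with $w_s\in W_\kappa(v)$. The theorem follows.
\end{proof}

\begin{remark}
Over $\mathbf C$ the theorem is false already for $d=1$. By Abel's theorem, a curve of positive genus and a non-zero homomorphism from its Jacobian to $\mathbf R$ give a counterexample.
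\end{remark}

\section{Local cocycles}\label{s3}

Let $X$ be a smooth projective variety of dimension $n\ge2$ and let $L=k(X)$. A tuple of prime divisors is \emph{transversal at} a point $P$ if their local equations form part of a regular system of parameters at $P$. It is \emph{transversal} if it is transversal at each common point of its members. An element of $\Lambda^n\mathrm{Div}(X)$ is called transversal if it is a linear combination of wedge products of transversal $n$-tuples. A tuple $a=(a_1,\dots,a_n)$ of elements of $L^*$ is a \emph{transversal symbol} if $\dv a=\dv a_1\wedge\dots\wedge\dv a_n$ is transversal. Its class in $K_n^M(L)$ is denoted by $\{a\}$.

\begin{definition}
A \emph{cocycle} $\gamma$ assigns a real number $\gamma_P(V_1,\dots,V_n)$, alternating in the $V_i$, to every point $P$ and every $n$-tuple transversal at $P$. It is required that
$$\sum_{i=0}^n(-1)^i\gamma_P(V_0,\dots,\widehat{V_i},\dots,V_n)=0$$
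whenever any $n$ of $V_0,\dots,V_n$ are transversal at $P$.
\end{definition}

We put $\gamma_P(V_1,\dots,V_n)=0$ if some $V_i$ does not contain $P$, and extend by linearity. For a transversal $\theta\in\Lambda^n\mathrm{Div}(X)$ the sum $\gamma(\theta)=\sum_P\gamma_P(\theta)$ is finite. For a transversal symbol we write $\gamma(a)=\gamma(\dv a)$. Let $D_0,\dots,D_n$ be effective divisors such that any $n$ prime components, taken from $n$ different $D_i$, are transversal. Then linearity gives
\begin{equation}\label{cocycle}
\sum_{i=0}^n(-1)^i\operatorname{mult}_P(D_i)\,\gamma_P(D_0\wedge\dots\wedge\widehat{D_i}\wedge\dots\wedge D_n)=0.
\end{equation}

Cocycles are related to Milnor K-theory by the following result.

\begin{proposition}\label{detect}
Let $a$ be a transversal symbol and $\mathcal R$ a set of transversal symbols. Assume that every cocycle which vanishes on $\mathcal R$ vanishes on $a$. Then a positive multiple of $\{a\}$ lies in the subgroup generated by the classes of the elements of $\mathcal R$ and by $\bigcap_rl^rK_n^M(L)$.
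\end{proposition}

Call a valuation $\nu:L^*\to\zz^n$ \emph{full} if $\zz^n$ is ordered lexicographically and the image of $\nu$ has finite index. The residue field of a full valuation is $k$, so its centre on $X$ is a closed point. The vectors $\nu(x)$ and $\nu(1-x)$ are always linearly dependent. Hence $\partial_\nu\{a\}=\det(\nu(a_1),\dots,\nu(a_n))$ defines a homomorphism $K_n^M(L)\to\zz$.

\begin{lemma}\label{null}
Let $\xi\in K_n^M(L)$ satisfy $\partial_\nu\xi=0$ for all full valuations $\nu$. Then a positive multiple of $\xi$ lies in $\bigcap_rl^rK_n^M(L)$.
\end{lemma}

\begin{proof}
The hypothesis passes to finite extensions of $L$, and the conclusion descends from them by the transfer. By \cite[Theorem 4.1]{dJ} we may therefore assume that $\xi$ is a sum of symbols of units on $U=X\setminus B$, where $B$ is a strict normal crossing divisor. Choose a finite field over which $X$, the strata of $B$ and the units are defined. Kummer classes and cup products give an element $c\in H^n_{et}(U,\zz_l(n))$ fixed by the Frobenius.

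Let $B^{(b)}$ be the disjoint union of the $b$-fold intersections of components of $B$, with $B^{(0)}=X$. The Leray spectral sequence of $U\to X$ has an edge map
$$H^n_{et}(U,\qq_l(n))\longrightarrow H^0(B^{(n)},\qq_l).$$
The coordinates of the image of $c$ have the form $\pm\partial_\nu\xi$, so they vanish. The kernel of the edge map is filtered by subquotients of the spaces $H^{n-b}_{et}(B^{(b)},\qq_l(n-b))$ with $b<n$. These have non-zero weight $b-n$ by \cite{Del}, so the kernel has no non-zero Frobenius invariants. Hence $Mc=0$ for some $M>0$. Then $M\xi$ vanishes in $H^n(L,\mu_{l^r}^{\otimes n})$ for every $r$, and the norm residue theorem \cite{V} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{detect}]
Let $\mathcal S_P$ be the space of $\qq$-valued functions on the set of full valuations centred at $P$. For a tuple transversal at $P$, with local equations $t_i$, let $[V_1,\dots,V_n]_P\in\mathcal S_P$ be the function $\nu\mapsto\partial_\nu\{t_1,\dots,t_n\}$. It does not depend on the choice of the $t_i$.

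Suppose that any $n$ of $V_0,\dots,V_n$ are transversal at $P$. Then each $t_i$ lies in the ideal generated by the others, so the minimum of the $\nu(t_i)$ is attained at least twice. Consequently
$$\sum_i(-1)^i[V_0,\dots,\widehat{V_i},\dots,V_n]_P(\nu)=\partial_\nu\{t_1/t_0,\dots,t_n/t_0\}=0.$$
Thus every linear form on $\bigoplus_P\mathcal S_P$ defines a cocycle. For a transversal symbol $a'$ the element $\sum_P[\dv a']_P$ of this direct sum is the function $\nu\mapsto\partial_\nu\{a'\}$. The hypothesis now implies that the function attached to $a$ is a rational linear combination of the functions attached to elements of $\mathcal R$. It remains to clear denominators and apply Lemma \ref{null}.
\end{proof}

We shall also need a supply of cocycles which vanish on all symbols. Let $b(V_1,\dots,V_{n-1};C)$ be any real function of $n-1$ prime divisors and an irreducible curve, alternating in the divisors. Its \emph{coboundary} is
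$$(\delta b)_P(V_1,\dots,V_n)=\sum_{i=1}^n(-1)^{n-i}b(V_1,\dots,\widehat{V_i},\dots,V_n;C_i),$$
where $C_i$ is the unique component of $\bigcap_{h\ne i}V_h$ which contains $P$.

\begin{lemma}\label{cobound}
A coboundary is a cocycle, and it vanishes on all transversal symbols.
\end{lemma}

\begin{proof}
In the cocycle identity the terms cancel in pairs. Let $a$ be a transversal symbol and let $\sigma$ be an $(n-1)$-tuple of prime divisors. Let $m_V$ be the coefficient of $\sigma\wedge V$ in $\dv a$. The divisor $\sum_Vm_VV$ is a contraction of $\dv a_1\wedge\dots\wedge\dv a_n$, so it is principal. By transversality, the coefficient with which a value $b(\sigma;C)$ occurring in $(\delta b)(a)$ is counted equals the degree of this divisor on $C$. This degree is zero.
\end{proof}

\section{The vanishing theorem}\label{s4}

We keep the notation of Section \ref{s3}. Let $G$ be a finite group of automorphisms of $X$ and let $F=L^G$. A strict normal crossing divisor is \emph{$G$-strict} if it is $G$-stable and any two conjugate components are equal or disjoint.

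\begin{theorem}\label{vanish}
Let $\gamma$ be a cocycle which vanishes on all transversal symbols $(f_1,\dots,f_{n-1},u)$ with $f_i\in F^*$ and $u\in L^*$. Let $B$ be a $G$-strict normal crossing divisor and let $a_1,\dots,a_n$ be units on $X\setminus B$. Then $\gamma(a_1,\dots,a_n)=0$.
\end{theorem}

For a divisor $V$ put $NV=\sum_{g\in G}gV$. If $V$ is principal then $NV$ is the divisor of an element of $F^*$.

We first add general divisors to $B$ in order to have enough principal divisors; the same device is used in \cite{LQ}. Choose a sufficiently ample $G$-invariant divisor $H$ such that $H+D$ is very ample for every component $D$ of $B$. Form a list of prime divisors $E_1,E_2,\dots$ as follows. Take one representative of each orbit of components of $B$, and then, one after another, $n+1$ general members of $|H|$ and of each $|H+D|$. Put $A_i=NE_i$, and call the prime components of the $A_i$ \emph{special}. By Bertini's theorem, special divisors taken from distinct $A_i$ are transversal. In particular no point lies on $n+1$ of the $A_i$. So for any point $P$, each of these linear systems has a listed member $E$ with $P\notin NE$. Every $E_i$ is linearly equivalent to such a member or to a difference of two of them. This gives the following property:
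\begin{enumerate}
\item[(L)] for every $i$ and every $P$ there is $f\in F^*$ such that $\dv f-A_i$ is a linear combination of those $A_h$ which do not contain $P$.
\end{enumerate}

For a set of indices $I$ let $A_I$ be the wedge product of the $A_i$, $i\in I$, in increasing order. For $0\le j\le n-1$ let $\Sigma_j$ be the set of points lying on at least $j$ of the $A_i$. An irreducible component $Z$ of $\Sigma_j$ is smooth of dimension $n-j$. It is contained in exactly $j$ of the $A_i$, whose indices form a set $I(Z)$. Let $G_Z$ be the subgroup which fixes $Z$ pointwise. Let $\Sigma_j^\circ$ be the set of points of $\Sigma_j$ which lie on only one component $Z$ and have stabilizer $G_Z$. It is dense, open and $G$-stable.

Let $H_0,\dots,H_n$ be distinct multiples of $H$, so large that no special divisor belongs to any $|H_i|$. Consider a tuple $v_S\in\prod_{i\in S}|H_i|$ with $S\subset\{0,\dots,n\}$. Let $\Bad_j(v_S)$ be the set of points $P\in\Sigma_j$ such that the orbit $GP$ meets every $v_i$, $i\in S$, and such that either $P\notin\Sigma_j^\circ$ or some $v_i$ contains more than one point of $GP$. Stabilizers are locally constant on $\Sigma_j^\circ$, so these sets are the fibres of a closed subset of $X\times\prod|H_i|$.

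\begin{definition}
The tuple $v_S$ is \emph{admissible} if for all $T\subset S$ and all $j\ge 0$:
\begin{enumerate}
\item when $j+|T|\le n$, any $j$ special divisors from distinct $A_i$, together with one conjugate of each $v_i$, $i\in T$, form a transversal tuple of prime divisors;
\item when $j+|T|<n$, one has $\dim\Bad_j(v_T)<n-j-|T|$.
\end{enumerate}
\end{definition}

Admissibility is an open condition, and the empty tuple is admissible.

\begin{lemma}\label{extend}
Let $v_S$ be admissible, let $i\notin S$, and let $Q\subset X$ have at most one point. For a general $v_i\in|H_i|_Q$ the tuple $(v_S,v_i)$ is admissible and $v_i\cap GQ=Q$. If $j=n-|S|-1\ge0$ then moreover $\Bad_j(v_S,v_i)\subset GQ$.
\end{lemma}

\begin{proof}
The system $|H_i|_Q$ defines an immersion of $X\setminus Q$ and has no fixed tangent direction at $Q$. Bertini's theorem gives the transversality conditions, and clearly $v_i\cap GQ=Q$.

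Let $T\subset S$ and $e=n-j-|T|\ge1$. The points of $\Sigma_j$ whose orbits meet all members of $v_T$ form a set $\Sigma$ of dimension $e$. Let $P\in\Bad_j(v_T,v_i)\setminus GQ$. One possibility is that $P\in\Bad_j(v_T)$, a set of dimension at most $e-1$, and $v_i$ meets $GP$, which is one condition on $v_i$. The other is that $P\in\Sigma$ and $v_i$ contains two points of $GP$, which is two conditions. So for general $v_i$ the set $\Bad_j(v_T,v_i)\setminus GQ$ has dimension at most $e-2$. For $e\ge2$ this is the required inequality, and for $e=1$ it gives the last assertion.
\end{proof}

For an admissible tuple $v=(v_{j+1},\dots,v_n)$ put
$$\langle v\rangle=Nv_{j+1}\wedge\dots\wedge Nv_{n-1}\wedge v_n.$$
Note that no norm is applied to the last entry. The element $A_I\wedge\langle v\rangle$ is transversal for $|I|=j$. We say that a point $P$ is \emph{simple} for $v$ if $P\in v_n$ and each $v_i$ contains exactly one point of $GP$. In this case $\operatorname{mult}_P(Nv_i)$ is the order of the stabilizer of $P$, so it does not depend on $v$.

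\begin{proposition}\label{induct}
Let $\gamma$ be as in Theorem \ref{vanish} and let $0\le j\le n-1$. After subtracting a coboundary from $\gamma$ one has
\begin{equation}\label{goal}
\gamma_P(A_I\wedge\langle v\rangle)=0
\end{equation}
for all $I$ with $|I|=j$, all admissible $v=(v_{j+1},\dots,v_n)$ and all $P$ simple for $v$.
\end{proposition}

\begin{proof}
By Lemma \ref{cobound}, subtracting a coboundary preserves the hypothesis on $\gamma$. We use induction on $j$, so for $j>0$ we assume that $\gamma$ itself satisfies the conclusion for $j-1$. Put $d=n-j$. Call $v=(v_{j+1},\dots,v_n)$ \emph{good} if it is admissible and $\Bad_j(v)$ is empty. The good tuples form an open set $\U$, which is non-empty by Lemma \ref{extend}. It is stable under replacing any $v_i$ by a conjugate.

\medskip\noindent\emph{Step 1. For fixed $P$ and $I$, the left hand side of (\ref{goal}) is a degenerate function on the set of admissible $v$ for which $P$ is simple.}

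It is enough to consider finitely many $v$. Let $v_j$ be a general member of $|H_j|$ through $P$. By Lemma \ref{extend} all the tuples $(v_j,v)$ are admissible, and $P$ is simple for them. Apply (\ref{cocycle}) to the $n+1$ divisors
$$A_i\ (i\in I),\quad Nv_j,\quad Nv_{j+1},\ \dots,\ Nv_{n-1},\quad v_n.$$
The terms which omit one of the $A_i$ vanish by the inductive assumption. The term which omits $Nv_j$ is a fixed non-zero multiple of our function. Each remaining term is independent of one of $v_{j+1},\dots,v_n$.

\medskip\noindent\emph{Step 2. The global relation.}

Let $f_1,\dots,f_j\in F^*$ have divisors which are linear combinations of the $A_i$. Write $\dv f_1\wedge\dots\wedge\dv f_j=\sum_Im_IA_I$. For admissible $v$ put
$$\Omega(v)=\sum_Im_I\sum_P\gamma_P(A_I\wedge\langle v\rangle).$$
Suppose that the box spanned by $v$ and $v'$ consists of admissible tuples, and let $\dv h_i=v_i-v'_i$. The alternating sum of $\Omega$ over the box is the value of $\gamma$ on the transversal symbol
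$$(f_1,\dots,f_j,\ N_{L/F}h_{j+1},\dots,N_{L/F}h_{n-1},\ h_n),$$
so it is zero. Given finitely many admissible $v$, choose general $v'_{j+1},\dots,v'_n$ one after another. By Lemma \ref{extend}, in the box spanned by $v$ and $v'$ all tuples other than $v$ are good. We draw two conclusions. First, $\Omega$ is degenerate. Second, if $\Omega$ vanishes on good tuples then it vanishes on all admissible tuples.

By (L), for any $I$ and any $P\in\bigcap_{i\in I}A_i$ we can choose $f_1,\dots,f_j$ so that $m_I=1$, and $m_{I'}=0$ for all other $I'$ with $P\in\bigcap_{i\in I'}A_i$. We call such a choice \emph{adapted} to $(I,P)$.

\medskip\noindent\emph{Step 3. Good tuples.}

Let $W\subset X^d$ be the set of tuples $(x_{j+1},\dots,x_n)$ of points of $\Sigma_j$ which lie in one orbit. Its irreducible components are the varieties
$$\{(g_{j+1}P,\dots,g_{n-1}P,P):P\in Z\},$$
where $Z$ is a component of $\Sigma_j$ and $g_i\in G$. For $v\in\U$, condition (U1) follows from admissibility and (U2) from $\Bad_j(v)=\emptyset$. For $w\in W(v)$ the point $P=x_n$ is simple for $v$ and lies on a unique component $Z$. Put
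$$\phi(w,v)=m_{I(Z)}\,\gamma_P(A_{I(Z)}\wedge\langle v\rangle).$$
Then $\sum_w\phi(w,v)=\Omega(v)$. Steps 1 and 2 show that Theorem \ref{abel} applies. For a given $Z$ use a choice of the $f_i$ with $m_{I(Z)}=1$, and consider the diagonal copy of $Z$ in $W$. We obtain a degenerate function $b_Z(v)=\sum_{i>j}b_{Z,i}(v_\hi)$ on $\U$ such that
\begin{equation}\label{bz}
\gamma_P(A_{I(Z)}\wedge\langle v\rangle)=b_Z(v)\qquad\text{for all }P\in Z\cap v_{j+1}\cap\dots\cap v_n.
\end{equation}
This intersection is not empty. Hence $b_Z(v)$ does not change when some $v_i$ with $i<n$ is replaced by $gv_i$ with $g\in G_Z$.

For each $Z$ choose a tuple $\sigma_Z$ of prime divisors containing $Z$, one from each $A_i$ with $i\in I(Z)$. Let $\mu_Z$ be the product of their multiplicities in the $A_i$. For $v\in\U$, $i>j$ and a curve $C\subset Z$ set
$$b(\sigma_Z,v_\hi;C)=(-1)^{n-i}\,\mu_Z^{-1}\,|G_Z|^{1-d}\,b_{Z,i}(v_\hi).$$
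Extend $b$ by antisymmetry, and by zero to all other arguments. These prescriptions do not conflict. Indeed, the systems $|H_i|$ are distinct and contain no special divisor, and $Z$ is the only component of the intersection of the members of $\sigma_Z$ which contains $C$. Since $b$ vanishes unless exactly $j$ of its divisors are special, only the terms which omit one of the last $d$ divisors contribute to $(\delta b)_P(A_I\wedge\langle v\rangle)$. In particular the assertion of Step 1 holds for $\delta b$ too.

Let $P$ and $v$ be as in (\ref{bz}). Then $gv_i$ contains $P$ exactly when $g\in G_Z$. Therefore
$$(\delta b)_P(A_{I(Z)}\wedge\langle v\rangle)=|G_Z|^{1-d}\sum_{g_{j+1},\dots,g_{n-1}\in G_Z}b_Z(g_{j+1}v_{j+1},\dots,g_{n-1}v_{n-1},v_n)=b_Z(v).$$
Replace $\gamma$ by $\gamma-\delta b$. The conclusions of Steps 1 and 2 remain true, and the left hand side of (\ref{bz}) is now zero. The element $\langle v\rangle$ does not change if the $v_i$ with $i<n$ are replaced by conjugates. So (\ref{goal}) holds for all good $v$, all $I$ and all $P$. By Step 2, $\Omega$ vanishes on all admissible tuples, for every choice of the $f_i$.

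\medskip\noindent\emph{Step 4. Admissible tuples.}

Let $v$ be admissible and let $P\in\bigcap_{i\in I}A_i$ be simple for $v$. Let $x_i$ be the point of $v_i\cap GP$. Choose one after another general members $v'_i\in|H_i|$ through $x_i$. By Lemma \ref{extend}, every tuple $u\ne v$ in the box spanned by $v$ and $v'$ is admissible, has $P$ as a simple point, and satisfies $\Bad_j(u)\subset GP$. By Step 1 it is enough to prove (\ref{goal}) for these tuples. So we may assume that $\Bad_j(v)\subset GP$.

If $P\in\Sigma_j^\circ$ then $v$ is good, and Step 3 applies. This proves (\ref{goal}) at all simple points of $\Sigma_j^\circ$, for all admissible tuples.

For an arbitrary $P$, choose the $f_i$ adapted to $(I,P)$ and consider the equation $\Omega(v)=0$. A point $P'\ne P$ which can contribute to $\Omega(v)$ lies in $\Sigma_j\cap v_n$, and its orbit meets all the $v_i$. Since $v_n\cap GP=\{P\}$, it is not in $GP$ and hence not in $\Bad_j(v)$. So $P'$ is a simple point of $\Sigma_j^\circ$, and its contribution is zero by the case just treated. What remains of the equation is (\ref{goal}).
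\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}]
By Lemma \ref{cobound} we may assume that $\gamma$ satisfies the conclusion of Proposition \ref{induct} for $j=n-1$. It is enough to show that $\gamma_P(D_1,\dots,D_n)=0$ for any $n$ distinct components of $B$ through a point $P$. Since $B$ is $G$-strict, the $D_h$ lie in distinct orbits, and near $P$ the divisor $A_i$ containing $D_h$ is a positive multiple of $D_h$. A general $v_n\in|H_n|$ through $P$ is admissible, and $P$ is simple for it. By (\ref{goal}),
$$\gamma_P(D_1,\dots,\widehat{D_h},\dots,D_n,v_n)=0$$
for all $h$. The cocycle identity for $D_1,\dots,D_n,v_n$ now gives the result.
\end{proof}

\section{The norm residue homomorphism for tori}\label{s5}

We can now prove the results stated in the introduction.

\begin{theorem}\label{main}
Let $F$ be a field of transcendence degree $n\ge1$ over $\bar\ff_p$, let $L/F$ be an algebraic extension, and let $l\ne p$. Then every element of $K_n^M(L)$ has a positive multiple in
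$$K_{n-1}^M(F)\cdot L^*+\bigcap_rl^rK_n^M(L).$$
Consequently the norm residue homomorphism
$$K_{n-1}^M(F)\otimes L^*\otimes\qz\longrightarrow H^n(L,\qz(n))$$
is surjective.
\end{theorem}

The proof uses de Jong's equivariant alterations \cite[Theorem 7.3]{dJ}, in the following form. Let a finite group $G_1$ act faithfully on a projective variety $X_1$, and let $B_1$ be a proper closed $G_1$-stable subset. Then there are a smooth projective variety $X$, a finite group $G$ of automorphisms of $X$, a surjection $G\to G_1$ and an equivariant alteration $X\to X_1$ with two properties. The field $k(X)^G$ is purely inseparable over $k(X_1)^{G_1}$, and the preimage of $B_1$ is contained in a $G$-strict normal crossing divisor.

\begin{proof}
For $n=1$ the first assertion is trivial, so let $n\ge2$. It is enough to treat a symbol $\{a\}=\{a_1,\dots,a_n\}$. We may replace $F$ by the subfield $k(t_1,\dots,t_n)$ generated by a transcendence basis, and then $L$ by $F(a_1,\dots,a_n)$.

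Let $L_1$ be a normal closure of $L/F$, let $G_1=\operatorname{Aut}(L_1/F)$, and let $X_1$ be the normalization of $\mathbf P^n$ in $L_1$. Let $B_1$ be the union of the conjugates of the supports of the $\dv a_i$. Take $X$ and $G$ as above, and put $L'=k(X)$ and $F'=L'^G$. Then $F'/F$ is purely inseparable. By Theorem \ref{vanish} and Proposition \ref{detect} there is $M>0$ such that
$$M\{a\}_{L'}\in K_{n-1}^M(F')\cdot L'^*+\bigcap_rl^rK_n^M(L').$$
After multiplying $M$ by a power of $p$ we may replace $F'$ by $F$ in this formula. Applying the transfer $N_{L'/L}$ and the projection formula, we see that $M[L':L]\{a\}$ lies in the required subgroup.

For the second assertion, $H^n(L,\qz(n))=K_n^M(L)\otimes\qz$ by \cite{V}. Since $\qz$ is divisible, any $\xi\otimes\lambda$ can be written as $M\xi\otimes\lambda'$ for any $M>0$. It remains to note that the elements of $\bigcap_rl^rK_n^M(L)$ contribute zero to this tensor product.
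\end{proof}

For a torus $T$ over $F$, the Kummer sequences give a homomorphism $T(F)\otimes\qz\to H^1(F,T\{l\})$. Its cup product with the symbols of $K^M_{n-1}(F)$ is the map (\ref{torusmap}).

\begin{theorem}\label{torus}
Let $F$ be a field of transcendence degree $n\ge1$ over $\bar\ff_p$, and let $l\ne p$. For every torus $T$ over $F$ the homomorphism
$$K_{n-1}^M(F)\otimes T(F)\otimes\qz\longrightarrow H^n(F,T\{l\}(n-1))$$
is surjective.
\end{theorem}

\begin{proof}
For $T=R_{L/F}\gm$, with $L/F$ finite and separable, Shapiro's lemma identifies this map with the one in Theorem \ref{main}. An arbitrary $T$ is a quotient of a finite product $T'$ of such tori, and $T'\{l\}\to T\{l\}$ is surjective. Since $\operatorname{cd}_l(F)\le n$, the induced map on $H^n$ is surjective too. The theorem follows by naturality in $T$.
\end{proof}

\begin{remark}\label{sharp}
Let $L=k(t_1,\dots,t_n)$ and $F=k(t_1^l,\dots,t_n^l)$.

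The last entry cannot be taken in $F$ as well. Let $\zeta$ be a primitive $l$-th root of unity. Let $\nu$ and $\nu'$ be the full valuations defined by the systems of parameters $(t_1-1,t_2,\dots,t_n)$ and $(t_1-\zeta,t_2,\dots,t_n)$. They agree on $F$, so $\partial_\nu-\partial_{\nu'}$ vanishes on the image of $K_n^M(F)$. It takes the value $1$ on $\{t_1-1,t_2,\dots,t_n\}$. Hence $K_n^M(F)\otimes\qz$ does not map onto $H^n(L,\qz(n))$.

For $n\ge2$ the coefficients $\qz$ cannot be replaced by $\zz/l^r$. Let $\nu$ be defined by $(t_1,\dots,t_n)$. Then $\partial_\nu\{t_1,\dots,t_n\}=1$, while $\partial_\nu$ is divisible by $l$ on every symbol which has an entry in $F$.
\end{remark}

\begin{cor}\label{cd}
Let $F$ have transcendence degree $n\ge2$ over $\bar\ff_p$, and let $F_\infty$ be obtained by adjoining all $l$-power roots of all elements of $F$. Then $\operatorname{cd}_l(F_\infty)\le n-1$.
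\end{cor}

\begin{proof}
Let $L$ be a finite extension of $F_\infty$. The elements of $F^*$ are divisible in $L^*$ by all powers of $l$, so $H^n(L,\qz)=0$ by Theorem \ref{main}. The group $H^{n-1}(L,\qz)$ is divisible by \cite{V}. Hence $H^n(L,\zz/l)=0$. Passing to the limit, $H^n(-,\zz/l)$ vanishes on an $l$-Sylow subgroup of the absolute Galois group of $F_\infty$.
\end{proof}

\end{document}
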